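\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\operatorname{in}}
\newcommand{\Out}{\operatorname{out}}
\newcommand{\head}[1]{\bigskip\begin{center}\textsc{#1}\end{center}\nopagebreak}
\newcommand{\st}[1]{\par\medskip\noindent\textsc{#1}\ }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\large\textsc{Brownian motions in Polish groups\\ generate exactly the seamless noises}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
A noise is generated by a Brownian motion in a Polish group if and only if, after one null set is discarded, no two of its samples differ at just one instant. The group can be given a bi-invariant metric. The noises of L\'evy processes in Polish groups are described as well. The proof uses a metric of Graev type and planar diagrams. Two black noises fall on opposite sides: the noise of the directed landscape is generated by a group-valued Brownian motion, while every L\'evy process in a Polish group adapted to the Brownian web is deterministic.
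\end{quote}

\head{Introduction}

A continuous process with stationary independent increments in a Lie group solves a stochastic differential equation driven by finitely many Wiener processes (It\^o \cite{Ito}, Yosida \cite{Yo}). In a diffeomorphism group countably many suffice (Baxendale \cite{Ba}). In a general topological group there is no equation to write. One can still ask what kind of randomness the process contains, that is, what \emph{noise} is formed by the $\sigma$-fields $\F_{s,t}$ of its increments.

Tsirelson \cite{Ts98} posed the problem in this form. He proved that the noise is white, of finite or countable dimension, for the unitary group of Hilbert space and for every commutative Polish group. He conjectured that some Polish group gives more; see also \cite[Sect.~8c]{Ts04a} and \cite[Sect.~8]{Ts04b}. Which noises, then, come from Polish groups? A necessary condition appears in \cite{Ts98}: all martingales are continuous, in both directions of time. I know of no proposed converse. Noises that are not white exist \cite{TV}, but the familiar examples, such as coalescing flows \cite{Ts04a,LR} and the directed landscape \cite{DOV,HP}, are made of irreversible operations and display no group.

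This paper answers the question. By the definition of a noise, for each instant $s$ a sample is determined by its past and its future, outside a null set that may depend on $s$. Call the noise \emph{seamless} if one null set serves all $s$. The main result is that a noise is generated by a Brownian motion in a Polish group if and only if it is seamless. For an arbitrary noise we identify the largest part that such Brownian motions can generate. If jumps are allowed, the criterion becomes this: whatever the past and the future of an instant fail to determine is recorded by the jump of a subordinator.

The group can always be chosen with a bi-invariant metric. So this class of groups, which looks close to the commutative one, already produces every noise that any Polish group does.

The criterion divides black noises into different kinds. The noise of the directed landscape is seamless. In particular the conjecture of \cite{Ts98} holds, and a basic model of random growth is an example. The noise of the Brownian web has continuous martingales in both directions of time, yet it has no nonconstant seamless random variable. No Polish group detects any part of it.

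The necessity of the criterion is easy. For sufficiency a group has to be built. We take formal products of pieces of samples and of their inverses, and we charge a small price for replacing a piece by a similar one or for deleting a short piece. The difficulty is to show that many cheap operations cannot join two dissimilar samples. Cancellation in a free group is planar, and planarity limits the number of instants at which the operations of a given price cut a sample. Seamlessness then recovers what was lost at these instants.

The construction follows the pattern of Graev's metrics on free groups \cite{Gr}, which are computed by noncrossing matchings (see \cite{Us00}). A metric defined by counting relators is used by Gowers and Long \cite{GL}, and planar diagrams were used by Remmers \cite{Re} to embed semigroups in groups. What is needed here in addition is an estimate involving all scales at once, for words that can be subdivided indefinitely.

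Sect.~1 states the results. Sect.~2 studies seamless random variables. Sections 3 and 4 construct the group and contain no probability. Sect.~5 applies the construction to noises. Sect.~6 treats the Brownian web and is independent of Sections 3 and 4.

\st{Definition.} A \emph{L\'evy process} in a Polish group $G$ is a process $(X(t))_{t\in\R}$ with $X(0)=e$, whose paths are right-continuous with left limits, and whose increments $X_{s,t}=X(t)X(s)^{-1}$ are stationary, and independent over disjoint intervals. It is a \emph{Brownian motion} if its paths are continuous. It is a \emph{subordinator} if $G=\R$ and its paths are nondecreasing.

\head{1. Seamless noises versus pivotal instants}

\st{1.1 Definition} (after \cite{Ts98}). A \emph{noise} consists of a standard probability space $(\Omega,\F,P)$, a group $(T_h)_{h\in\R}$ of measure preserving transformations, continuous in probability, and $\sigma$-fields $\F_{s,t}$ ($s\le t$) that together generate $\F$, such that

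(a) $f$ is $\F_{s,t}$-measurable if and only if $f\circ T_h$ is $\F_{s+h,t+h}$-measurable;

(b) for $r\le s\le t$, the $\sigma$-fields $\F_{r,s}$ and $\F_{s,t}$ are independent and generate $\F_{r,t}$.

\medskip

All $\sigma$-fields contain the null sets, and a \emph{full set} is a set of probability one. For a finite union $A$ of intervals, $\F_A$ has the evident meaning. The space $L_2(\F_A)$ is the tensor product of the spaces of the intervals of $A$, and conditioning on $\F_A$ and then on $\F_B$ amounts to conditioning on $\F_{A\cap B}$. Also, $\F_{s,t}$ is generated by the $\F_{a,b}$ with $s<a<b<t$; see \cite[Lemma 2.1 and its proof]{Ts98}.

A L\'evy process $X$ on $\Omega$ is \emph{adapted} to the noise if $X_{s,t}$ is $\F_{s,t}$-measurable and $X_{s,t}\circ T_h=X_{s+h,t+h}$. It \emph{generates} the noise if moreover the $X_{s,u}$, $u\in[s,t]$, generate $\F_{s,t}$. In \cite{Ts98} an adapted Brownian motion is called a continuous representation, and a generating one is called faithful. A nontrivial noise is \emph{black} if every adapted real L\'evy process is deterministic.

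For each pair of rationals $a<b$ fix a Borel function $\xi_{a,b}:\Omega\to[0,1]$ generating $\F_{a,b}$. Two points $\omega,\omega'$ \emph{agree} on an open interval $I$ if $\xi_{a,b}(\omega)=\xi_{a,b}(\omega')$ whenever $[a,b]\subset I$. They \emph{differ at most at $s$} if they agree on $(-\infty,s)$ and on $(s,\infty)$. Another choice of the functions $\xi_{a,b}$ gives the same relations on a full set, for all $I$ at once.

\st{1.2 Definition.} A random variable $f$ is \emph{seamless} if there is a full set $\Omega_0$ such that $f(\omega)=f(\omega')$ whenever $\omega,\omega'\in\Omega_0$ differ at most at some $s\in\R$. A noise is \emph{seamless} if all its random variables are. Equivalently, some full set contains no two distinct points that differ at most at one instant.

\medskip

The white noise is seamless, because Brownian paths are continuous. The Poisson noise is not: adding a point at a uniformly chosen instant of $(0,1)$ gives a sample with an absolutely continuous law. Pivotal instants need not be jumps. Warren's noise of splitting \cite{Wa} attaches independent signs to the local minima of a Brownian path. Reversing the sign at the minimum over $(0,1)$ preserves the measure and changes the sample at one instant only.

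\st{1.3 Definition.} A \emph{continuous flow} over a noise is a family $(X_{s,t})_{s<t}$ of $\F_{s,t}$-measurable random elements of a Polish space, with the following property for some fixed, possibly partial, binary operation $*$ on that space. For almost every $\omega$, the map $(s,t)\mapsto X_{s,t}(\omega)$ is continuous, and $X_{r,t}(\omega)=X_{s,t}(\omega)*X_{r,s}(\omega)$ for all $r<s<t$.

\medskip

No continuity or cancellation is required of the operation. Here is the main result.

\st{1.4 Theorem.} The following conditions on a noise are equivalent.

(a) The noise is seamless.

(b) The $\sigma$-field $\F$ is generated by a continuous flow.

(c) The noise is generated by a Brownian motion in a Polish group.

(d) The noise is generated by a Brownian motion $X$ in a Polish group with a bi-invariant metric, and each $\F_{s,t}$ is generated by the single increment $X_{s,t}$.

\medskip

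The events with seamless indicators form a $\sigma$-field $\cS$, and a random variable is seamless if and only if it is $\cS$-measurable. Put $\cS_{s,t}=\cS\cap\F_{s,t}$.

\st{1.5 Theorem.} For every noise, the $\sigma$-fields $\cS_{s,t}$ form a seamless noise. Every adapted Brownian motion in a Polish group is $\cS$-measurable, and one such Brownian motion generates $\cS$.

\st{1.6 Theorem.} The following conditions on a noise are equivalent.

(a) There are an adapted subordinator $J$ and a full set $\Omega_0$ with the following property. If $r<s<t$, and two points of $\Omega_0$ agree on $(r,s)$ and on $(s,t)$ and give the same value to $J(s)-J(s-)$, then they agree on $(r,t)$.

(b) The noise is generated by a L\'evy process in a Polish group.

(c) The noise is generated by a L\'evy process in a Polish group with a bi-invariant metric.

\medskip

The proofs of these three theorems are completed in Sect.~5. Following \cite{Ts98}, call $G_1$ \emph{Brown subordinate} to $G_2$ if every noise generated by a Brownian motion in $G_1$ is generated by one in $G_2$.

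\st{1.7 Corollary.} There is a Polish group with a bi-invariant metric to which all Polish groups are Brown subordinate. The noises generated by Brownian motions in this group are exactly the seamless ones. The same is true of the homeomorphism group of the Hilbert cube.

\st{Proof.} Doucha \cite{Do} constructed a Polish group with a bi-invariant metric that contains every such group as a topological subgroup. The homeomorphism group of the Hilbert cube contains every Polish group \cite{Us86}. Apply Theorem 1.4.\qed

The directed landscape \cite{DOV} is a random continuous function $\mathcal L(x,s;y,t)$, $s<t$, stationary in time and independent over disjoint time intervals. Almost surely it satisfies
\[
\mathcal L(x,r;y,t)=\max_{w}\bigl(\mathcal L(x,r;w,s)+\mathcal L(w,s;y,t)\bigr)
\]
for all $x,y$ and all $r<s<t$. Thus the functions $\mathcal L(\cdot,s;\cdot,t)\in C(\R^2)$ are a continuous flow. Himwich and Parekh \cite{HP} proved that the noise they generate is black. Theorem 1.4 gives the following.

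\st{1.8 Corollary.} The black noise of the directed landscape is generated by a Brownian motion in a Polish group with a bi-invariant metric.

\medskip

This group is not Brown subordinate to Hilbert space, as required by \cite[Conjecture 1.11]{Ts98}. The black noise of coalescing Brownian motions behaves in the opposite way.

\st{1.9 Theorem.} Every seamless random variable of the noise of the Brownian web is constant. Every L\'evy process in a Polish group adapted to this noise is deterministic.

\head{2. The seamless part of a noise}

A random variable turns out to be seamless when it can be recovered after any one short interval is erased, even an interval chosen with knowledge of the sample.

\st{2.1 Lemma.} A bounded random variable $f$ is seamless if and only if for every $\eps>0$ there are countably many open intervals $I_k$ covering $\R$, and $f_k\in L_\infty(\F_{\R\setminus I_k})$, such that
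\[
\E\sup_k|f-f_k|\le\eps .
\]

\st{Proof.} Let $f$ be seamless, $|f|\le1$, and take $\Omega_0$ from 1.2. Give $\Omega$ a Polish topology. By Lusin's theorem there is a compact $K\subset\Omega_0$ with $P(K)>1-\eps$ on which $f$ and all $\xi_{a,b}$ are continuous.

For some $n$ we have $|f(\omega)-f(\omega')|\le\eps$ whenever $\omega,\omega'\in K$ agree on $(-\infty,s-1/n)$ and on $(s+1/n,\infty)$ for some $s$. Otherwise take counterexamples $\omega_n,\omega'_n,s_n$ and pass to a subsequence converging in $K\times K\times[-\infty,\infty]$. The two limit points differ at most at one instant and give different values to $f$, which is impossible.

Let $I_k=((k-1)/n,(k+1)/n)$, $k\in\mathbb Z$. Let $\xi^k$ be the collection of those $\xi_{a,b}$ for which $[a,b]$ misses the closure of $I_k$. Put
\[
f_k(\omega)=\min\{f(\omega'):\omega'\in K,\ \xi^k(\omega')=\xi^k(\omega)\},
\]
with the value $0$ if the set is empty. The minimum is lower semicontinuous on the compact set $\xi^k(K)$, so $f_k$ is a Borel function of $\xi^k$. We have $\sup_k|f-f_k|\le\eps$ on $K$, hence $\E\sup_k|f-f_k|\le3\eps$.

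Conversely, take $I_k^j,f_k^j$ for $\eps=2^{-j}$. On a full set, $\sup_k|f-f_k^j|\to0$ as $j\to\infty$, and each $f_k^j$ is a function of the $\xi_{a,b}$ with $[a,b]\cap I_k^j=\emptyset$. Let two points of this set differ at most at $s$. For each $j$ choose $k$ with $s\in I_k^j$. The two points give the same value to $f_k^j$, and in the limit to $f$.\qed

In particular $\cS$ is preserved by every automorphism of $(\Omega,P)$ that permutes the $\F_{s,t}$ according to an affine map of time.

\st{2.2 Lemma.} (a) The $\sigma$-fields $\cS_{s,t}$ generate $\cS$ and form a noise on the quotient space $\Omega/\cS$.

(b) This noise has a full set on which, for all $r<s<t$, agreement on $(r,s)$ and on $(s,t)$ implies agreement on $(r,t)$. In particular it is seamless.

\st{Proof.} (a) Let $f$ be bounded and seamless, $A$ an interval, and $g\in L_\infty(\F_{\R\setminus A})$. Take $I_k,f_k$ from Lemma 2.1. The product $f_kg$ is measurable with respect to $\F_{\R\setminus(A\cap I_k)}$, so $\E(f_kg\,|\,\F_A)$ is $\F_{A\setminus I_k}$-measurable. Moreover
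\[
\E\sup_k\bigl|\E(fg\,|\,\F_A)-\E(f_kg\,|\,\F_A)\bigr|\le\eps\|g\|_\infty .
\]
Hence $\E(fg\,|\,\F_A)$ is seamless. Taking $g=1$ and $A\uparrow\R$ shows that the $\cS_{s,t}$ generate $\cS$.

Now let $f\in L_\infty(\cS_{r,t})$ and $r<s<t$. Taking $A=(r,s)$ and all $g\in L_\infty(\F_{s,t})$, we get $f\in L_2(\cS_{r,s})\otimes L_2(\F_{s,t})$. In the same way $f\in L_2(\F_{r,s})\otimes L_2(\cS_{s,t})$. The intersection of these two subspaces is $L_2(\cS_{r,s})\otimes L_2(\cS_{s,t})$. This proves 1.1(b), and 1.1(a) follows from the invariance of $\cS$.

(b) Let the functions $\xi_{a,b}$ now generate $\cS_{a,b}$. Apply Lemma 2.1, in the original noise, to $f=\xi_{a,b}$, and replace $f_k$ by $\E(f_k\,|\,\cS_{a,b})$. This does not increase $\E\sup_k|f-f_k|$. By (a), the projection of $L_2(\F_{a,b})$ onto $L_2(\cS_{a,b})$ is the tensor product of the projections for the pieces into which $I_k$ cuts $(a,b)$. Therefore the new $f_k$ is measurable with respect to $\cS_{(a,b)\setminus I_k}$. It is thus almost surely a function of the $\xi_{a',b'}$ with $[a',b']\subset(a,b)\setminus I_k$.

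If $r<a<b<t$ and $s\in I_k$, each such $[a',b']$ lies in $(r,s)$ or in $(s,t)$. The last paragraph of the proof of Lemma 2.1 now applies, for all rational $a<b$ at once.\qed

\st{2.3 Lemma.} All members of a continuous flow are seamless.

\st{Proof.} Take a full set on which the conditions of 1.3 hold and $X_{a,b}$ is a function of $\xi_{a,b}$ for all rational $a<b$. Let two of its points differ at most at $s$. They give the same value to $X_{a,b}$ for rational $a<b$ with $s\notin[a,b]$. By continuity the same holds for all real $a<b$ with $s\notin(a,b)$. If $a<s<b$, use $X_{a,b}=X_{s,b}*X_{a,s}$.\qed

\head{3. From segments to a group}

Let $(T_t)$ be a jointly continuous action of $\R$ on a metrizable space $Z$, and let $K_1\subset K_2\subset\cdots$ be compact subsets of $Z$. Put
\[
\Sigma_n=\{(T_uz,\ell): z\in K_n,\ -n\le u\le u+\ell\le n\},\qquad \Sigma=\bigcup_n\Sigma_n\subset Z\times[0,\infty).
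\]
An element $a=(z,\ell)$ of $\Sigma$ is a \emph{segment} of \emph{length} $|a|=\ell$. We write $a=a_1\cdots a_p$, and call the $a_i$ \emph{subsegments} of $a$, if
\[
\ell=\ell_1+\dots+\ell_p,\qquad a_i=(T_{\ell_1+\dots+\ell_{i-1}}z,\ \ell_i),\qquad \ell_i\ge0.
\]
Each $\Sigma_n$ is compact and contains the subsegments of its elements.

Suppose that $d$ is a continuous pseudometric on $\Sigma$ with two properties.

\medskip

(A) Always $d(a,a')\ge\bigl||a|-|a'|\bigr|$, and $d(a,a')=0$ if $|a|=|a'|=0$.

(B) Let $a=a_1a_2$ and $a'=a'_1a'_2$ with $|a_1|=|a'_1|$ and $|a_2|=|a'_2|$. Then $d(a,a')=0$ if and only if $d(a_1,a'_1)=d(a_2,a'_2)=0$.

\st{3.1 Theorem.} There are a Polish group $G$ with a bi-invariant metric and a map $\Psi:\Sigma\to G$ such that

(a) $\Psi$ is continuous on each $\Sigma_n$;

(b) $\Psi(a)=\Psi(a_1)\Psi(a_2)$ whenever $a=a_1a_2$;

(c) $\Psi(a)=\Psi(a')$ if and only if $d(a,a')=0$.

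\medskip

We first make (B) quantitative.

\st{3.2 Lemma.} There are numbers $\eta_m>0$ with $\eta_{m+1}\le\eta_m/4$ and the following property. Let $a=a_1\cdots a_p$ and $a'=a'_1\cdots a'_p$ belong to $\Sigma_m$, with $p\le4m+1$. Suppose that for each $i$ at least one of the two numbers $d(a_i,a'_i)$ and $\max(|a_i|,|a'_i|)$ is at most $(2m+1)\eta_{m+1}$. Then $d(a,a')\le\eta_m$.

\st{Proof.} Put $\eta_1=1$. Suppose that $\eta_m$ is chosen and that there are counterexamples for arbitrarily small values of $\eta_{m+1}$. Adding pieces of length zero, we may assume $p=4m+1$. By compactness, along a subsequence the two segments and all their pieces converge. In the limit $d(a,a')\ge\eta_m$. On the other hand $d(a_i,a'_i)=0$ for each $i$, by continuity and (A). So $|a_i|=|a'_i|$, and (B) gives $d(a,a')=0$, a contradiction.\qed

Let $\Gamma$ be the group with a generator $[a]$ for each segment $a$ of rational length, and with the relations $[a]=[a_1][a_2]$ whenever $a=a_1a_2$ and the lengths are rational. We single out two kinds of elements of $\Gamma$.

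A \emph{brick of level $m$} is an element $[b][b']^{-1}$, where $b,b'\in\Sigma_m$ have the same rational length, and $d(c,c')\le\eta_m$ for every two subsegments $c$ of $b$ and $c'$ of $b'$ that have the same starting offset and the same length.

A \emph{chip of level $m$} is an element $[c]$ or $[c]^{-1}$ with $|c|\le\eta_m$.

For $g\in\Gamma$ define
\[
\|g\|=\inf\Bigl\{\sum_{l=1}^L\frac1{m_l}\ :\ g=\prod_{l=1}^L g_lr_lg_l^{-1},\quad g_l\in\Gamma,\quad r_l\text{ a brick or chip of level }m_l\Bigr\}.
\]
Every generator is a product of chips, so $\|g\|<\infty$. The function $\|\cdot\|$ is subadditive, and invariant under inversion and conjugation. Thus $\|gh^{-1}\|$ is a bi-invariant pseudometric. Let $G$ be the completion of the associated metric group; we keep the notation $[a]$ for images in $G$. The next statement, proved in Sect.~4, prevents $G$ from collapsing.

\st{3.3 Proposition.} If $a,a'\in\Sigma_n$ have rational lengths and $\|[a][a']^{-1}\|<1/(n+1)$, then $d(a,a')\le\eta_n$.

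\st{Proof of Theorem 3.1.} Fix $n\le m$. Let $a,a'\in\Sigma_n$ have rational lengths, $|a|\le|a'|$, and write $a'=a''c$ with $|a''|=|a|$. We claim that if $d(a,a')$ is small enough, depending only on $n$ and $m$, then $[c]$ is a chip of level $m$ and $[a][a'']^{-1}$ is a brick of level $m$. The first assertion follows from (A). If the second failed, compactness would give two segments at distance zero with corresponding subsegments at distance at least $\eta_m$, contrary to (B).

It follows that $\|[a][a']^{-1}\|\le2/m$. So $a\mapsto[a]$ is uniformly continuous, with respect to $d$, on the segments of $\Sigma_n$ of rational length. For $a\in\Sigma$ define $\Psi(a)$ as the limit of $[b]$ over initial subsegments $b$ of $a$ with rational lengths tending to $|a|$. On each $\Sigma_n$ the map $\Psi$ is uniformly continuous with respect to $d$. This gives (a) and the ``if'' part of (c). Property (b) passes to the limit from rational lengths. The compact sets $\Psi(\Sigma_n)$ generate a dense subgroup, so $G$ is separable.

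Finally, let $\Psi(a)=\Psi(a')$. For every large $n$, Proposition 3.3 applies to sufficiently long initial subsegments of $a$ and $a'$ of rational lengths. Hence $d(a,a')\le\eta_n$, and $\eta_n\to0$.\qed

\head{4. A planarity argument}

This section proves Proposition 3.3. Write
\[
[a][a']^{-1}=\prod_{l=1}^L g_lr_lg_l^{-1},\qquad \sum_l\frac1{m_l}<\frac1{n+1}.
\]
From now on ``brick'' and ``chip'' refer to the factors $r_l$, counted with multiplicity. All their levels exceed $n+1$. For every $m\ge1$, at most $m$ of them have level $m+1$. Consequently
\begin{equation}
\text{the total length of the chips of level $>m$ is at most }\ \eta_{m+1}\sum_{i\ge0}\frac{m+i}{4^{i}}\le2m\,\eta_{m+1}.\tag{4.1}
\end{equation}

The equality in $\Gamma$ follows from finitely many defining relations. Choose $q$ so that all segments occurring in it, or in those relations, have lengths in $q^{-1}\mathbb Z$. Call the segments of length $1/q$ \emph{letters}. Splitting into letters turns each segment involved into a positive word, and each relation into an identity of words. Therefore the unreduced word
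\[
a^{-1}\,(g_1r_1g_1^{-1})\cdots(g_Lr_Lg_L^{-1})\,a'
\]
is trivial in the free group on the letters.

We draw this word. Put its symbols at the points $1,\dots,M$ of the real axis, with $a^{-1}$ at $1,\dots,\alpha$ and $a'$ at $\beta+1,\dots,M$.

Free cancellation gives a noncrossing matching of all the symbols, each with its inverse. Draw it by disjoint semicircles below the axis.

Above the axis, in each block $g_lr_lg_l^{-1}$, join symmetric positions by concentric semicircles, except that the symbols of a chip are left unjoined. Each upper semicircle either joins a symbol of $g_l$ to its inverse, or joins corresponding letters of the two sides $b,b'$ of a brick $bb'^{-1}$.

The semicircles form disjoint simple curves. Each curve is closed, or is an arc whose ends are symbols of $a^{-1}$, of $a'$, or of chips. Every semicircle joins symbols with opposite exponents. We can therefore orient all curves so that they move upward at symbols with exponent $+1$ and downward at symbols with exponent $-1$.

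Let $\Delta$ be the union of the closed lower half-disc with diameter $[0,M+1]$ and the closed upper half-disc with diameter $[\alpha+\frac13,\beta+\frac23]$. It is a closed topological disc containing all the curves. They touch its boundary exactly at the symbols of $a^{-1}$, where they start, and at those of $a'$, where they end.

Next we draw disjoint directed line segments, called \emph{bars}. The bar $\sigma_-$ is $[0,\alpha+\frac13]$, directed westward. The bar $\sigma_+$ is $[\beta+\frac23,M+1]$, directed eastward. Both are assigned level $n$. Each brick $bb'^{-1}$ has a vertical bar of the same level, directed downward. It lies in the open upper half-plane and crosses exactly the semicircles joining $b$ to $b'$.

Each bar passes its letters in the order of time. Checking the three kinds of bars, we see that \emph{wherever a bar meets a curve, it passes from the left of the curve to its right}.

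Call a curve a \emph{thread} if it runs from $a^{-1}$ to $a'$. Number the threads $L_1,\dots,L_N$ in their order along $\sigma_-$. They are disjoint cross-cuts of $\Delta$. They divide it into \emph{strips} $A_0,\dots,A_N$, with $A_{k-1}$ on the left of $L_k$ and $A_k$ on its right. Each chip lies in one strip, because no thread meets the part of the axis that carries its letters.

\st{4.2 Lemma.} (a) A bar meets each thread at most once. The indices of the threads it meets form an interval, and they occur in increasing order.

(b) If two bars both meet $L_k$ and $L_{k+1}$, these two threads meet them in the same order.

(c) Let $\sigma$ be one of $\sigma_\pm$, or a bar meeting both $L_k$ and $L_{k+1}$. The number of points at which $\sigma$ meets curves of $A_k$ other than threads is at most the number of chip letters in $A_k$.

\st{Proof.} (a) A bar can pass from $A_{k-1}$ to $A_k$, and never back.

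(b) Both threads start on $\sigma_-$ and end on $\sigma_+$. Together with pieces of $\sigma_\pm$ they bound the Jordan domain $A_k$. The pieces of the other bars that cross this domain are disjoint cross-cuts, so their endpoints cannot interlace.

(c) Suppose $\sigma$ is the bar of a brick. Its piece in $A_k$ divides $A_k$ into two parts, and every crossing of that piece by a curve goes from the same part to the other. So a curve of $A_k$ that crosses it does so once, and is not closed. If $\sigma=\sigma_\pm$, a curve meeting $\sigma$ also does so once and is not closed. An arc that is not a thread has an end at a chip letter, in the same strip. Different arcs have different ends.\qed

Let $J=\{i,\dots,j\}$ be a nonempty interval of indices. A bar \emph{spans} $J$ if it meets all $L_k$, $k\in J$. By 4.2(b), the bars spanning $J$ occur in the same order on all these threads.

Suppose the bar $\sigma$ of a brick $bb'^{-1}$ spans $J$. Let $\In(\sigma,J)$ be the subsegment of $b$ from its letter on $L_i$ to its letter on $L_j$, inclusive. Let $\Out(\sigma,J)$ be the corresponding subsegment of $b'$. If the brick has level $m$, then
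\begin{equation}
d\bigl(\In(\sigma,J),\Out(\sigma,J)\bigr)\le\eta_m.\tag{4.3}
\end{equation}
In the same way define the subsegments $\Out(\sigma_-,J)$ of $a$ and $\In(\sigma_+,J)$ of $a'$.

\st{4.4 Lemma.} Let $m>n$. Let $\sigma,\tau$ be bars of level at most $m$ spanning $J=\{i,\dots,j\}$, with $\sigma$ before $\tau$. Suppose that

(a) every bar met strictly between $\sigma$ and $\tau$ by some $L_k$, $k\in J$, has level greater than $m$;

(b) every chip in $A_i,\dots,A_{j-1}$ has level greater than $m$.

\noindent Then $d\bigl(\Out(\sigma,J),\In(\tau,J)\bigr)\le\eta_m$.

\st{Proof.} We use downward induction on $m$. Suppose first that $m$ is at least as large as all levels in the picture. Then there are no bars as in (a) and no chips as in (b). By 4.2(c), both segments consist only of their letters on $L_i,\dots,L_j$. A curve changes its letter only where it crosses the bar of a brick. So the two segments are equal.

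Now assume the lemma for $m+1$. Call $k\in\{i,\dots,j-1\}$ a \emph{break} if $A_k$ contains a chip of level $m+1$, or if some bar of level $m+1$ meets exactly one of $L_k,L_{k+1}$. By 4.2(a), each brick or chip is responsible for at most two breaks. So there are $p\le2m$ breaks. Cutting $J$ between $k$ and $k+1$ at each break gives intervals $J_0,\dots,J_p$.

Fix one of them, $J'$. A bar of level $m+1$ that meets one thread of $J'$ spans $J'$. List the bars of this kind lying between $\sigma$ and $\tau$, in order, as $\sigma_1,\dots,\sigma_h$. Then $h\le m$. Put $\sigma_0=\sigma$ and $\sigma_{h+1}=\tau$. Each consecutive pair in this list satisfies the hypotheses of the lemma for $m+1$ and $J'$. Use the induction hypothesis $h+1$ times and (4.3) $h$ times:
\[
d\bigl(\Out(\sigma,J'),\In(\tau,J')\bigr)\le(2h+1)\eta_{m+1}\le(2m+1)\eta_{m+1}.
\]

The two segments to be compared belong to $\Sigma_m$, and they split as
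\begin{align*}
\Out(\sigma,J)&=\Out(\sigma,J_0)\,c_1\,\Out(\sigma,J_1)\cdots c_p\,\Out(\sigma,J_p),\\
\In(\tau,J)&=\In(\tau,J_0)\,c'_1\,\In(\tau,J_1)\cdots c'_p\,\In(\tau,J_p).
\end{align*}
Here $c_\nu,c'_\nu$ consist of the letters in the strip of the $\nu$-th break, and may have length zero. By 4.2(c), hypothesis (b) and (4.1), their lengths are at most $2m\eta_{m+1}$. There are $2p+1\le4m+1$ pieces in each splitting. Lemma 3.2 completes the induction.\qed

\st{Proof of Proposition 3.3.} Suppose $N\ge1$, and let $J=\{1,\dots,N\}$. Then
\[
a=c_0\,\Out(\sigma_-,J)\,c_1,\qquad a'=c'_0\,\In(\sigma_+,J)\,c'_1 .
\]
Lemma 4.4 with $m=n+1$ shows that the middle pieces are at distance at most $\eta_{n+1}$. By 4.2(c) and (4.1), the four outer pieces have lengths at most $2n\eta_{n+1}$. If $N=0$, the same bound holds for $|a|$ and $|a'|$ themselves. In both cases Lemma 3.2 gives $d(a,a')\le\eta_n$.\qed

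\head{5. From the group back to the noise}

We first choose coordinates in which the shift is continuous. For positive rationals $b,h$, take a measurable version of the process $v\mapsto\xi_{0,b}\circ T_v$ and form the continuous stationary process
\[
u\longmapsto\frac1h\int_u^{u+h}\xi_{0,b}\circ T_v\,dv .
\]
Enumerate these processes as $z_1,z_2,\dots$, and let $\lambda_j=b+h$ for the pair that defines $z_j$. Then $z_j(u)$ is $\F_{u,u+\lambda_j}$-measurable. Letting $h\to0$ shows that $\F_{s,t}$ is generated by the $z_j(u)$ with $s<u<t-\lambda_j$.

We may therefore assume that $\Omega=C(\R,[0,1])^{\mathbb N}$, with locally uniform convergence in each coordinate, and that $T_t$ is the shift. We may also choose the $\xi_{a,b}$ anew so that $z,z'$ agree on $(s,t)$ exactly when
\[
z_j(u)=z'_j(u)\quad\text{for all $j$ and all }u\in(s,t-\lambda_j).
\]
This relation is compatible with all real shifts. Put $\chi_{j,\ell}(u)=\max\bigl(0,\min(u,\ell-\lambda_j-u)\bigr)$ and
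\[
d_0\bigl((z,\ell),(z',\ell')\bigr)=|\ell-\ell'|+\sum_j2^{-j}\sup_u\bigl|\chi_{j,\ell}(u)z_j(u)-\chi_{j,\ell'}(u)z'_j(u)\bigr| .
\]
This is a continuous pseudometric on $\Omega\times[0,\infty)$. It vanishes exactly when $\ell=\ell'$ and $z,z'$ agree on $(0,\ell)$.

\st{Proof of Theorem 1.4.} The implications (d)$\Rightarrow$(c)$\Rightarrow$(b) are trivial, and Lemma 2.3 gives (b)$\Rightarrow$(a).

Assume (a). Then $\cS=\F$. Take a Borel full set $\Omega_0$ as in Lemma 2.2(b), and let
\[
Z=\{z\in\Omega: T_tz\in\Omega_0\text{ for Lebesgue-almost all }t\}.
\]
This set is shift-invariant, and it is full by Fubini's theorem. Any two of its points are moved into $\Omega_0$ by a common shift, so $Z$ also has the property in 2.2(b). Hence $d_0$ satisfies (A) and (B) on $Z\times[0,\infty)$.

Choose increasing compact sets $K_n\subset Z$ with $P(K_n)\to1$, and take $G$ and $\Psi$ from Theorem 3.1. For $z\in\bigcup_nK_n$ and $s\le t$ put
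\[
X_{s,t}(z)=\Psi(T_sz,\,t-s)^{-1}.
\]
By 3.1(a), this is Borel in $z$ and continuous in $(s,t)$. By 3.1(b), $X_{r,t}=X_{s,t}X_{r,s}$. Clearly $X_{s,t}\circ T_h=X_{s+h,t+h}$ almost surely. By 3.1(c), $X_{s,t}(z)=X_{s,t}(z')$ if and only if $z,z'$ agree on $(s,t)$. Two Borel maps between standard Borel spaces that have the same level sets generate the same $\sigma$-field, by Lusin's separation theorem. So $X_{s,t}$ generates $\F_{s,t}$.

The process $X(t)=X_{0,t}$ for $t\ge0$, $X(t)=X_{t,0}^{-1}$ for $t<0$, is the Brownian motion required in (d).\qed

\st{Proof of Theorem 1.5.} Combine Lemmas 2.2 and 2.3 with Theorem 1.4, applied to the noise $(\cS_{s,t})$.\qed

To treat jumps we stretch each of them into an interval of auxiliary time. This device is familiar from Marcus's stochastic equations \cite{Ma}.

\st{Proof of Theorem 1.6.} The implication (c)$\Rightarrow$(b) is trivial.

(b)$\Rightarrow$(a). Let $X$ generate the noise. Put $g_s=X(s)X(s-)^{-1}$, and let $\rho$ be a compatible right-invariant metric on the group. The instants $s$ with $\rho(g_s,e)>1/k$ form a locally finite set, stationary and independent over disjoint intervals. So they form a Poisson process, of some finite rate $c_k$.

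Choose a Borel injection $\kappa:G\to[0,1]$ with $\kappa(e)=0$, such that $\kappa(g)\le2^{-k}/(1+c_k)$ when $k$ is the least positive integer with $\rho(g,e)>1/k$. The sums
\[
J(t)-J(s)=\sum_{s<v\le t}\kappa(g_v)
\]
have finite expectation and define an adapted subordinator. Its jump at $s$ determines $g_s$.

Take a full set on which, for all rational $a<b$, $X_{a,b}$ is a function of $\xi_{a,b}$, and $\xi_{a,b}$ is a function of the increments of $X$ over rational subintervals of $[a,b]$. Suppose two points of this set agree on $(r,s)$ and on $(s,t)$, and have the same $g_s$. For rational $a,b$ with $r<a<s\le b<t$,
\[
X_{a,b}=\bigl(X(b)X(s)^{-1}\bigr)\,g_s\,\bigl(X(s-)X(a)^{-1}\bigr).
\]
Each outer factor is $e$, or a limit of increments over rational intervals inside $(s,t)$ or $(r,s)$. If $a=s$, only the first factor is present. Hence the two points have the same increments over all rational $[a,b]\subset(r,t)$, and so they agree on $(r,t)$.

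(a)$\Rightarrow$(c). Let $U$ be the space of continuous nondecreasing surjections $u:\R\to\R$ with $u(0)=0$, under locally uniform convergence. The formula
\[
\theta_v(z,u)=\bigl(T_{u(v)}z,\ u(v+\cdot)-u(v)\bigr)
\]
defines a continuous action of $\R$ on $\Omega\times U$. For a sample $z$ let $u_z(v)=\inf\{t:t+J(t)>v\}$. Then $u_z\in U$, and the jump of $J$ at $s$ is the length of the interval $u_z^{-1}(s)$. For each $t$, almost surely,
\begin{equation}
\theta_{t+J(t)}(z,u_z)=(T_tz,\,u_{T_tz}).\tag{5.1}
\end{equation}

Let $Z$ consist of the pairs $(z,u)$ with the following property for Lebesgue-almost all $t$: the point $T_tz$ lies in $\Omega_0$, and for every $s$ the jump at $s$ of its path $J$ equals the length of $u^{-1}(s+t)$. The set $Z$ is $\theta$-invariant. By Fubini's theorem it contains $(z,u_z)$ for almost all $z$. Using a common shift as before, we see that the implication in (a) holds for any two points of $Z$, with the jump at $s$ read as the length of $u^{-1}(s)$.

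On $Z\times[0,\infty)$ use the continuous pseudometric
\[
d\bigl((z,u,\ell),(z',u',\ell')\bigr)=|\ell-\ell'|+\sup_{v\ge0}|u(v\wedge\ell)-u'(v\wedge\ell')|+d_0\bigl((z,u(\ell)),(z',u'(\ell'))\bigr).
\]
Property (A) and the ``only if'' part of (B) are clear. For the ``if'' part, split two segments of length $\ell$ at $\ell_1$, and suppose that corresponding pieces are at distance zero. Then $u=u'$ on $[0,\ell]$, and $z,z'$ agree on $(0,s)$ and on $(s,u(\ell))$, where $s=u(\ell_1)$. If $s=0$ or $s=u(\ell)$, there is nothing more to prove. Otherwise the intervals $u^{-1}(s)$ and $u'^{-1}(s)$ lie inside $(0,\ell)$, so they coincide. Then (a) shows that $z,z'$ agree on $(0,u(\ell))$. This proves (B).

By Lusin's theorem there are increasing compact sets $K_n\subset Z$ whose union contains $(z,u_z)$ almost surely. Apply Theorem 3.1 to the action $\theta$, and put
\[
X_{s,t}(z)=\Psi\bigl(\theta_{s+J(s)}(z,u_z),\ t+J(t)-s-J(s)\bigr)^{-1}.
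\]
By 3.1(a) and 3.1(b), these are the increments of a right-continuous process with left limits. They are stationary by (5.1). By 3.1(c), knowing $X_{s,t}$ amounts to knowing $z$ up to agreement on $(s,t)$, together with the increments of $J$ within $[s,t]$. Since $J$ is adapted, $X_{s,t}$ generates $\F_{s,t}$.\qed

\head{6. The coalescing case}

We use the following standard description of the noise of the Brownian web; see \cite[Sect.~7]{Ts04a} and \cite{LR}. It is generated by random nondecreasing right-continuous maps $W_{s,t}:\R\to\R$, independent over disjoint time intervals. For fixed $r<s<t$ and $x$ we have $W_{r,t}(x)=W_{s,t}(W_{r,s}(x))$ almost surely. The \emph{paths} $t\mapsto W_{s,t}(x)$ from finitely many fixed points $(x,s)$ are standard Brownian motions, independent until they meet and equal afterwards. The law is invariant under shifts of time and space and under Brownian scaling. The noise is black.

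The instants at which a forward path touches a dual path are known to be pivotal for the web \cite{NRS}. We need only the following consequence, which has a direct proof.

\st{6.1 Lemma.} The indicator $f$ of the event $\{W_{0,1}(0)>0\}$ is not seamless.

\st{Proof.} For $0<t<1$ put $x_t=W_{0,t}(0)$ and $y_t=\inf\{x:W_{t,1}(x)>0\}$. Then $y_t$ is $\F_{t,1}$-measurable and has law $N(0,1-t)$, and $f=1_{\{x_t>y_t\}}$ almost surely. Let $t_k=k/n$, and consider only those $k$ for which $[t_k,t_{k+1}]\subset[\frac13,\frac23]$. Below, $c$ and $C$ denote positive constants independent of $n$ and $\eps$.

Suppose $f$ is seamless, and let $\eps>0$. Apply Lemma 2.1 and round the approximations to $0$ or $1$. For large $n$, each $[t_k,t_{k+1}]$ lies in one interval of the covering. We obtain $\{0,1\}$-valued variables $f_k$, measurable with respect to $\F_{\R\setminus(t_k,t_{k+1})}$, such that
\[
P(f\ne f_k\text{ for some }k)\le\eps .
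\]

The event $B_k=\{|x_{t_k}-y_{t_{k+1}}|<n^{-1/2}\}$ belongs to $\F_{\R\setminus(t_k,t_{k+1})}$ and has probability at least $cn^{-1/2}$. The increment $x_{t_{k+1}}-x_{t_k}$ is independent of this $\sigma$-field and has law $N(0,1/n)$. So on $B_k$ both values of $f$ have conditional probability at least $c$. Consequently the number $N$ of indices $k$ for which $B_k$ occurs and $f\ne f_k$ satisfies $\E N\ge c\sqrt n$.

The density of $y_{t_{k+1}}$ is bounded, so $P(B_k\,|\,\F_{0,t_k})\le Cn^{-1/2}$. Let $j+1<k$. On $B_j$, the two paths started at time $t_{j+1}$ from $x_{t_j}\pm n^{-1/2}$ have different positions at time $1$. In particular they have not met by time $t_k$. This last event belongs to $\F_{0,t_k}$ and has probability at most $C(k-j-1)^{-1/2}$. Hence
\[
P(B_j\cap B_k)\le Cn^{-1/2}(k-j-1)^{-1/2}.
\]
Summing, we get $\E N^2\le Cn$. Thus $P(N>0)\ge(\E N)^2/\E N^2\ge c$, a contradiction for small $\eps$.\qed

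To pass from one variable to all of them we use two conditionally independent copies of the flow. Such pairs appear in the filtering of flows by a subnoise \cite{LR}; compare also the coupled webs of \cite{HW}.

\st{Proof of Theorem 1.9.} Let $\omega,\omega'$ be two samples that are conditionally independent given $\cS$. Their joint law is defined by
\[
\E\bigl(f(\omega)g(\omega')\bigr)=\E\bigl(\E(f|\cS)\,\E(g|\cS)\bigr).
\]
Let $W,W'$ be the corresponding flows. By Lemma 2.2(a), conditioning on $\cS$ factorizes over disjoint time intervals, so the pair $(W,W')$ is independent over disjoint time intervals. In particular the paths of both flows are Brownian motions in their joint filtration $(\cG_t)$. By the remark after Lemma 2.1, the joint law is invariant under shifts and Brownian scaling.

Let $p=P\bigl(W_{0,1}(0)=W'_{0,1}(0)\bigr)$. If $p=1$, then $W_{0,1}(0)$ is $\cS$-measurable, contrary to Lemma 6.1. So $p<1$.

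Take a path $\pi$ of $W$ and a path $\pi'$ of $W'$ from fixed points, and put $D=\pi-\pi'$. Let $[s,t]$ be an interval on which both are defined. Independence and invariance give, for $v\ge s$ and $h>0$,
\[
P(D_v=0,\ D_{v+h}=0)=p\,P(D_v=0).
\]
Integrate over $v\in[s,t]$ and let $h\to0$. Translation is continuous in $L_1$, so the left side tends to $\int_s^tP(D_v=0)\,dv$. Since $p<1$, this integral vanishes. Thus the zero set of $D$ is almost surely Lebesgue null.

The variables $V_x=W_{0,1}(x)-x$ are unit vectors in $L_2$. The product $\E V_xV_y$ is nonnegative and at most the probability that the paths from $x$ and $y$ meet before time $1$. So $V_x\to0$ weakly as $|x|\to\infty$. Therefore the function
\[
\gamma(x)=\E\bigl(V_x\,W'_{0,1}(0)\bigr)
\]
satisfies $|\gamma|\le1$ and tends to zero at infinity. Divide $[s,t]$ into intervals of length $h$ with left endpoints $v_i$. The martingale property, independence and scaling give
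\[
\E\bigl((\pi_t-\pi_s)(\pi'_t-\pi'_s)\,\big|\,\cG_s\bigr)=\E\Bigl(\sum_ih\,\gamma\bigl(D_{v_i}/\sqrt h\bigr)\,\Big|\,\cG_s\Bigr).
\]
The sum is bounded by $t-s$ in absolute value. Since $D$ is continuous, the upper limit of its absolute value as $h\to0$ is at most the measure of $\{v\in[s,t]:|D_v|\le\delta\}$, for every $\delta>0$. So the sum tends to zero. Hence $\pi$ and $\pi'$ have zero quadratic covariation.

A finite system of coalescing Brownian motions has the predictable representation property, being built from independent Brownian motions, each stopped when its path merges into another. So a centered square integrable function of finitely many paths of $W$ is a sum of stochastic integrals against these paths, and likewise for $W'$. Any two such functions, one of $W$ and one of $W'$, are therefore orthogonal. By density, $\omega$ and $\omega'$ are independent. But $f(\omega)=f(\omega')$ for every $\cS$-measurable $f$. Hence $\cS$ is trivial.

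Finally, let $X$ be an adapted L\'evy process in a Polish group. Its jumps outside a given neighbourhood of $e$ are counted by an adapted Poisson process, which must vanish because the noise is black. So $X$ is a Brownian motion. By Lemma 2.3 it is $\cS$-measurable, and therefore deterministic.\qed

\renewcommand{\refname}{\centerline{\normalsize\normalfont\textsc{References}}}
\end{document}
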